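\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Ham}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Non-ergodicity without phase transition:\\
reversible PCA and stochastic Ising models in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct nearest-neighbour couplings on $\Z^3$, taking finitely many values, for which the Ising model has exactly one Gibbs measure, while its Glauber dynamics and the associated reversible Probabilistic Cellular Automaton each have uncountably many mutually singular stationary measures. So a local, non-degenerate, reversible dynamics may have stationary measures which are not Gibbs, and absence of phase transition does not imply ergodicity. For Glauber dynamics in dimensions one and two this is known to be impossible. The couplings are not translation invariant.
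\end{abstract}

\section{Introduction}

A Probabilistic Cellular Automaton (PCA) is a Markov chain on $S^{\Z^d}$, with $S$ finite, in which all spins are refreshed at once and independently, each according to the state of its neighbours. When such a dynamics is reversible, its reversible measures are Gibbs measures for a potential which can be read off from the updating rule \cite{KV,DPLR}. The same holds in continuous time for Glauber dynamics, also called stochastic Ising models. In finite volume the Gibbs measure is the only stationary measure. In infinite volume two basic questions arise (see \cite[Chapter IV]{Liggett}).
\begin{itemize}
\item[(Q1)] Is every stationary measure a Gibbs measure?
\item[(Q2)] Is the dynamics ergodic whenever the Gibbs measure is unique?
\end{itemize}

Positive answers are known in four situations. For \emph{attractive} dynamics, (Q2) follows from monotonicity. This is classical for Glauber dynamics \cite{Liggett} and was proved for reversible PCA by Louis \cite{Louis}, whose paper is our starting point. Under weak mixing the convergence is then exponentially fast \cite{MO,Louis}. For \emph{translation invariant stationary measures} of translation invariant dynamics, (Q1) follows from Holley's free energy method \cite{Holley,KV,DPLR}. In \emph{dimensions one and two}, Holley and Stroock \cite{HS} proved (Q1) for stochastic Ising models. Jahnel and K\"oppl \cite{JK} recently showed that in these dimensions every limit point of the evolution is Gibbs, which settles (Q2), and they do not assume that the dynamics is translation invariant. Finally, Marcovici and Taati \cite{MT} proved ergodicity in all dimensions when a \emph{product measure} is stationary, and noted that homogeneity is not needed there either. They record convergence to the set of Gibbs measures as an open question in general.

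\medskip

The purpose of this article is to show that from dimension three on, in the generality of \cite{JK}, the answer to both questions is negative. The counterexample is a nearest-neighbour Ising model without external field, with bounded site-dependent couplings. To our knowledge no non-Gibbs stationary measure was known for a reversible dynamics on $\Z^d$ with finitely many spin values, finite range, and rates bounded above and below. We do not settle (Q1) or (Q2) for translation invariant couplings.

A non-Gibbs stationary state dissipates free energy for ever, so this energy must come in from infinity. For deterministic gradient systems, such an influx in dimension three or more was studied by Gallay and Slijep\v{c}evi\'c \cite{GS}. The difficulty for spin systems is that positive rates allow no local conservation law, so that nothing is available to carry the energy. We use the couplings to build an infinite tree of \emph{shafts} joined by \emph{gears}. The twist of a shaft is almost conserved, because shafts become logarithmically thicker far from the origin. A vanishing torque applied at infinity then keeps the tree turning.

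\medskip

The results are stated in Section~\ref{Main} and the couplings are constructed in Section~\ref{Construction}. Sections~\ref{Proof1} and~\ref{Proof2} contain the proofs for Glauber dynamics and for PCA respectively.

\section{Main results}\label{Main}

Let $J=(J_{kl})$ be symmetric real couplings on the nearest-neighbour edges of $\Z^d$. The \emph{Ising model} has formal Hamiltonian $-\sum_{\{k,l\}}J_{kl}\sigma_k\sigma_l$, where $\sigma\in\{-1,+1\}^{\Z^d}$. A \emph{Glauber dynamics} flips the spin $\sigma_k$ at rate $g(\sigma_k\sum_lJ_{kl}\sigma_l)$, where $g>0$ and $g(u)=e^{-2u}g(-u)$. This includes the heat bath and Metropolis rates. A dynamics is \emph{ergodic} if its law converges to the same limit from every initial condition.

\begin{thm}\label{T1}
Let $d\ge3$. There exist nearest-neighbour couplings $J$ on $\Z^d$, taking finitely many values, such that:
\begin{itemize}
\item the Ising model has exactly one Gibbs measure;
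\item every Glauber dynamics for it has uncountably many mutually singular stationary measures.
\end{itemize}
In particular these dynamics are non-ergodic and have stationary measures which are not Gibbs.
\end{thm}

The PCA associated with $J$ is $P(d\sigma|\eta)=\bigotimes_kp_k(d\sigma_k|\eta)$, with
\begin{equation}\label{PCA}
p_k(s|\eta)=\frac12\Big(1+s\tanh\sum_lJ_{kl}\eta_l\Big).
\end{equation}
This is the updating rule of the class $\mathcal C_0$ of \cite{Louis}, with couplings depending on the site. It is reversible, and its potential $\varphi$ consists of the terms $-\log\cosh\sum_lJ_{kl}\sigma_l$, $k\in\Z^d$.

\begin{thm}\label{T2}
For the couplings constructed in the proof of Theorem~\ref{T1}, the potential $\varphi$ has exactly one Gibbs measure, and the PCA \eqref{PCA} has uncountably many mutually singular stationary measures.
\end{thm}

Since $J$ takes finitely many values, all rates and transition probabilities are bounded away from zero. By \cite{HS,JK}, the condition $d\ge3$ in Theorem~\ref{T1} is optimal.

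Here is the heuristic picture. At level $n$ of the tree there are $m^n$ shafts. For them to fit in $\Z^3$, a length $L_n\approx m^{n/2}$ suffices. Each gear halves the torque and shares the rotation among $m$ children. A shaft of level $n$ thus carries a torque of order $2^{-n}$ and turns at speed $(2/m)^n$. The torque lost to friction is about $L_n(2/m)^n$, which is negligible if $m$ is large. In the plane one would need $L_n\approx m^n$, and the mechanism would fail. The decay of the torque plays a second role: it makes the rare violations of the conservation law harmless.

It is enough to treat $d=3$, since for $d>3$ one may take $J=0$ outside a copy of $\Z^3$.

\section{Construction of the couplings}\label{Construction}

We first define a Hamiltonian $\Ham$ for variables $\xi_x\in\Z_q$, and then realise it exactly as a marginal of an Ising model.

Fix $p=2^8$, $m=p^2$ and $\eps=1/400$. Five large constants $\kappa,q,\beta,\gamma,M$ are chosen in this order, with $q$ a power of $2$ and $M$ an integer. We write $C_0$ for absolute constants, which do not depend on these five. We take $\beta\ge1$ so large that Lemma~\ref{Plate} holds, and we require
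\begin{equation}\label{Choice}
C_0\Big(\kappa^{-1/3}+\frac\kappa q+\frac\beta\gamma\Big)\le\eps,\qquad M\ge C_0\kappa q\gamma,
\end{equation}
for a sufficiently large $C_0$. Positive constants $C,c$ may depend on the couplings and on the dynamics, but on nothing else. For $n\ge0$ put
\[
w_n=1+\lfloor25n/\gamma\rfloor,\qquad b_n=\gamma w_n,\qquad L_n=p^nw_{n+1}+2,\qquad R_n=2^{n/10}.
\]
Then $25n\le b_n\le25n+\gamma$ and $w_{n+1}\le w_n+1$. Moreover
\begin{equation}\label{Scales}
e^{\eps b_n}\le CR_n,\qquad\sum_nm^nL_nw_ne^{-b_n}<\infty .
\end{equation}

\noindent\textbf{The Hamiltonian.}
A \emph{plate} of level $n$ is a $w_n\times w_n$ square grid of variables. Those of its bottom row are its \emph{contacts}, numbered $j=1,\dots,w_n$. A \emph{rotor} $e$ of level $n$ consists of $M$ such plates. Let $X_e(j)$ be the average of $e^{2\pi i\xi_x/q}$ over the $j$-th contacts of these plates. A \emph{shaft} of level $n$ is a sequence of $L_n$ rotors. There is one shaft of level $0$, and every shaft has $m$ children at the next level.

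Rotors are joined by \emph{links} $v$, which carry integer coefficients $A_{ve}$ and a weight $\lambda_v$. The links of level $n$ are of two kinds.
\begin{itemize}
\item An \emph{ordinary link} joins a rotor $e$ of level $n$ to the next rotor $f$ of its shaft. Here $A_{ve}=1$, $A_{vf}=-1$ and $\lambda_v=2^{-n}$.
\item A \emph{gear} joins the last rotor of a shaft of level $n$, with coefficient $2$, to the first rotors of its $m$ children, each with coefficient $-1$. Here $\lambda_v=2^{-n-1}$.
\end{itemize}
Rotors sharing a link are \emph{neighbours}. For every rotor $e$ except the very first one, $e_0$,
\begin{equation}\label{Balance}
\sum_{v\ni e}\lambda_vA_{ve}=0 .
\end{equation}
Let $\langle t\rangle\in(-\pi,\pi]$ be the representative of $t$ modulo $2\pi$. For points $X_e$ of the closed unit disc set
\[
V_v(X)=\Big\langle\sum_{e\in v}A_{ve}\arg X_e\Big\rangle^2\prod_{e\in v}\min(1,2|X_e|).
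\]
This function is non-negative and $C_0$-Lipschitz. For a link of level $n$ let $\Ham_v=\gamma\sum_{j\le w_n}V_v(X(j))$, and define
\begin{equation}\label{Hamiltonian}
\Ham=\beta\sum_{x\sim y}\one_{\{\xi_x\ne\xi_y\}}-\gamma\kappa\sum_e\sum_j|X_e(j)|^2+\sum_v\Ham_v ,
\end{equation}
where the first sum runs over the edges of all plates. The summands of the second sum are the \emph{self terms}. Together with the summands of the $\Ham_v$ they form the \emph{contact terms}.

To \emph{turn} a plate or a rotor by $t\in\Z_q$ is to add $t$ to all its variables. Turning each rotor $e$ by some $t_e$ preserves the first two sums in \eqref{Hamiltonian}. It also preserves $\Ham_v$ whenever $\sum_eA_{ve}t_e=0$.

\medskip

\noindent\textbf{Position in $\Z^3$.}
Label the shafts of level $n$ by $y\in\{0,\dots,p^n-1\}^2$, the parent of $y$ being $\lfloor y/p\rfloor$. Place the successive rotors of a shaft at successive heights, each level just above the previous one. All plates of a rotor lie on the same horizontal square. Along the shaft $y$, the corner of this square moves from $w_n\lfloor y/p\rfloor$ to $w_{n+1}y$ by linear interpolation, rounded down. Its coordinates change by at most $1$ at each step.

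If two shafts of level $n$ have different parents, then in some coordinate their corners differ by at least $w_n$, with the same sign, at both ends. So their squares are disjoint at every height. Hence each site of $\Z^3$ carries at most $mM$ variables, and the terms of $\Ham$ have bounded diameter.

\medskip

\noindent\textbf{Reduction to nearest-neighbour Ising spins.}
Representing general interactions by hidden spins is a known idea \cite{Younes,DC}. We need an exact version.

\begin{lemma}\label{Gadget}
Let $F$ be a real function on $\{-1,+1\}^{r+1}$ with $F(-\sigma)=F(\sigma)$. There is a finite graph of maximal degree $3$, with $r+1$ marked leaves, such that every subdivision of it carries couplings for which the sum of $\exp\sum J_{kl}\sigma_k\sigma_l$ over the unmarked spins is proportional to $e^F$.
\end{lemma}

\begin{proof}
Regard $F$ as a function of $\zeta=(\sigma_0\sigma_i)_{1\le i\le r}$, and add a constant so that $F\ge2$. For $\|F'-F\|_\infty\le1$ and $\omega\in\{-1,+1\}^r$ put
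\[
u_\omega=\log(e^{F'(\omega)}-1)-B\sum_i(1-\omega_i\zeta_i).
\]
As $B\to\infty$, the product $\prod_\omega(1+e^{u_\omega})$ tends to $e^{F'(\zeta)}$ uniformly. Now $1+e^{u_\omega}=\sum_{h_\omega=\pm1}e^{(1+h_\omega\sigma_0)u_\omega/2}$, and this exponent is a constant plus a pair interaction. We have thus obtained couplings on the complete graph with vertices $\sigma_i,h_\omega$, continuous in $F'$.

Expand each vertex into a tree so that all degrees are at most $3$, with one marked leaf in the tree of each $\sigma_i$. In a subdivision of the resulting graph, put each original coupling on one edge of the path that represents it, and put a coupling $B'$ on all other edges. As $B'\to\infty$ the suitably normalised weight converges uniformly to the previous one.

For $B$ and then $B'$ large, we therefore have a continuous map $\Phi$ such that $\|\Phi(F')-F'\|_\infty\le1$ and $e^{\Phi(F')}$ is realised up to a factor. By Brouwer's theorem, $F'\mapsto F+F'-\Phi(F')$ has a fixed point, at which $\Phi(F')=F$.
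\end{proof}

Represent each binary digit of each $\xi_x$ as the product of two Ising spins, called \emph{terminals}. Merge each self term with the contact term of the same index $j$ of an ordinary link containing its rotor. Every term of $\Ham$ is now an even function of terminals. There are finitely many types of terms, and each terminal occurs in at most five terms. For each term take the graph of Lemma~\ref{Gadget}, called its \emph{gadget}, with $F$ equal to minus that term. Glue the gadgets along the terminals, and give every terminal one more neighbour, its \emph{pendant}.

The graph so obtained has degrees at most $6$. It has a bounded-to-one map to $\Z^3$ which sends adjacent vertices to sites at bounded distance. By the usual three-dimensional routing (compare \cite{KB}), some subdivision of it, with paths of bounded length, is a subgraph of $\Z^3$. Indeed, label vertices and edges by finitely many labels, so that nearby objects have different labels, and dilate the lattice. According to its label, give each vertex a small cube whose coordinate ranges are not used by nearby objects. Inside this cube, lead its edges to well separated vertical lines. Likewise give each edge a horizontal plane not used by nearby objects. Route the edge along its first vertical line to that plane, inside the plane to its second vertical line while avoiding the other lines, and along that line to its end.

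We place all terminals at even sites, and we keep only the first edge of each path leading to a pendant. Gadgets receive the couplings of Lemma~\ref{Gadget}. Pendant edges receive a coupling $J_0$, to be fixed in Section~\ref{Proof2}, and all other edges receive $0$. This defines $J$, which takes finitely many values. Summing over the non-terminal spins gives back exactly the weight $e^{-\Ham}$.

\section{Proof of Theorem~\ref{T1}}\label{Proof1}

The proof rests on an almost conserved quantity $Q$ and on an observable $Y_n$ which measures the torque at level $n$.

\medskip

\noindent\textbf{The total twist.}
The \emph{value} of a plate is the most frequent value among its contacts. In case of a tie, take the one which appears first. Let $X_e$ be the average of $e^{2\pi it/q}$ over the values $t$ of the plates of $e$, and let $\theta_e=\arg X_e$. If $X_e=0$, set $\theta_e=2\pi t/q$, with $t$ the value of the first plate. Turning $e$ by $1$ always adds $2\pi/q$ to $\theta_e$. The \emph{twist} of a link is $\tau_v=\langle\sum_eA_{ve}\theta_e\rangle$.

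A rotor is \emph{tight} if at most a fraction $1/q$ of its contacts differ from the value of their plate, and \emph{loose} otherwise. Put $\delta=32(m+2)/q$. A link $v$ is \emph{good} if $|\tau_v|<\pi-\delta$ and all its rotors are tight and satisfy $|X_e|>1/2$. Otherwise it is \emph{bad}.

Fix a large $N$. The \emph{truncated system} consists of the levels $0,\dots,N$, without the gears of level $N$. The last rotors of the shafts of level $N$, their variables and their terminals are called \emph{frozen}. Let $\mu$ be the Gibbs measure of this finite system. We use the same letter for a law of the Ising spins and for the law it induces on $\xi$. Set
\[
Q=\sum_v\lambda_v\tau_v,\qquad\mu^a=\frac{e^{aQ}\mu}{\mu(e^{aQ})}\quad(0\le a\le1).
\]
Relative entropies satisfy
\begin{equation}\label{EntId}
H(\nu|\mu^a)=H(\nu|\mu)-a\nu(Q)+\log\mu(e^{aQ}).
\end{equation}

Let $\xi,\xi'$ agree on the frozen rotors, and put $\Delta_e=\langle\theta'_e-\theta_e\rangle$. Then $\tau'_v-\tau_v=\sum_eA_{ve}\Delta_e+2\pi r_v$, with integers $|r_v|\le C_0$. By \eqref{Balance},
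\begin{equation}\label{Conservation}
Q(\xi')-Q(\xi)=\Delta_{e_0}+2\pi\sum_v\lambda_vr_v .
\end{equation}
Say that $\xi,\xi'$ are \emph{close at $v$} if they differ on at most a fraction $1/q$ of the contacts of each rotor of $v$. Then
\begin{equation}\label{NoSlip}
r_v=0\quad\text{if $v$ is good in $\xi$ and $\xi,\xi'$ are close at $v$.}
\end{equation}
Indeed, a plate can change its value only if at least half of its contacts have changed or already differed from that value. This concerns at most a fraction $4/q$ of the plates of each rotor. So $|X'_e-X_e|\le8/q$, $|\Delta_e|\le32/q$ and $|\sum_eA_{ve}\Delta_e|\le\delta$.

\medskip

\noindent\textbf{Dirichlet form and torque.}
For a law $\nu$ of $\xi$, let $\phi=\sqrt{d\nu/d\mu}$ and
\[
D_x=\sum_{t\in\Z_q}\mu\big[(\phi(\xi+t\one_x)-\phi(\xi))^2\big],\qquad D(\nu)=\sum_{x\text{ not frozen}}D_x .
\]
The functional $D$ is convex in $\nu$. For an ordinary link $v$, let $z_v(\xi)=\exp(\Ham_v(\xi)-\Ham_v(\xi^v))$, where $\xi^v$ is obtained by turning the second rotor of $v$ by $-1$. Let $Z_s$ be the average of $z_v$ over the ordinary links of the shaft $s$, and
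\[
Y_n=-\,2^n\,m^{-n}\sum_{s\text{ of level }n}\log Z_s .
\]
This is a local function which does not depend on $N$.

The next four lemmas are proved at the end of this section.

\begin{lemma}\label{Bad}
A link $v$ of level $n$ satisfies $\mu^a(v\text{ bad})\le Ce^{-b_n}$. If the frozen rotors have the same law under $\nu$ as under $\mu^a$, then
\[
\sum_{n\le N}2^{-n}w_n\sum_{v\text{ of level }n}\nu(v\text{ bad})\le C(1+D(\nu)).
\]
\end{lemma}

\begin{lemma}\label{Transport}
For every law $\nu$ and every $n<N$, $\ \nu|Y_n-Y_{n+1}|\le C2^{-n/2}(1+D(\nu))$.
\end{lemma}

\begin{lemma}\label{Top}
$\mu^a|Y_N-2\pi a/q|\le C2^{-N}$.
\end{lemma}

\begin{lemma}\label{Unique}
The Hamiltonian $\Ham$ of the infinite system has exactly one Gibbs measure.
\end{lemma}

Laws on the truncated system are extended to $\Z^3$ by independent uniform spins.

\begin{prop}\label{Criterion}
Let $\rho_N$ be laws on the truncated systems such that $D(\rho_N)\le C$ and $H(\rho_N|\mu^a)\le C\sqrt N$. Under every weak limit point of $(\rho_N)$, $Y_n\to2\pi a/q$ almost surely.
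\end{prop}

\begin{proof}
Let $G=\{|Y_N-2\pi a/q|>2^{-N/2}\}$. Lemma~\ref{Top} gives $\mu^a(G)\le C2^{-N/2}$. By the entropy inequality,
\[
\rho_N(G)\le\frac{H(\rho_N|\mu^a)+\log2}{\log(1/\mu^a(G))}\longrightarrow0 .
\]
Summing Lemma~\ref{Transport} from $n$ to $N-1$, we see that every limit point $\rho$ satisfies $\rho\big(1\wedge|Y_n-2\pi a/q|\big)\le C2^{-n/2}$. This bound is summable in $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Under an Ising Gibbs measure, the law of $\xi$ is Gibbs for $\Ham$. Given $\xi$, the first spins of the pairs of terminals are independent and uniform. Given the terminals, the other spins split into finite independent groups with prescribed laws. So uniqueness follows from Lemma~\ref{Unique}.

Run the Glauber dynamics of the truncated system from $\mu^a$, suppressing the flips of the frozen terminals. Let $\nu_t=f_t\mu$ be its law at time $t$. For a set $B$ of spins, let $\Pi_B$ be the kernel which resamples $B$ from the conditional law of $\mu$, and let $\cE_B(f)=\mu[f\log(f/\Pi_Bf)]$. We claim that for every density $f$,
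\begin{equation}\label{Compare}
D(f\mu)\le C\sum_{k\text{ not frozen}}\cE_k(f).
\end{equation}
To see this, let $B$ consist of the terminals of a non-frozen variable $x$, their pendants, and the non-terminal spins of the gadgets touching them. Applying $\Pi_B$ resamples $\xi_x$ from its conditional law given the other variables. All conditional probabilities in $B$ are bounded below, and the Hellinger distance decreases under taking marginals. Hence
\[
D_x\le C\mu\big[(\sqrt f-\sqrt{\Pi_Bf})^2\big]\le C\mu[\Var_B\sqrt f]\le C\sum_{k\in B}\mu[\Var_k\sqrt f]\le C\sum_{k\in B}\cE_k(f).
\]
The sets $B$ have bounded size and bounded overlap, so \eqref{Compare} follows.

The dynamics is reversible for $\mu$, with rates bounded below. Thus $-\frac d{dt}H(\nu_t|\mu)$ is at least $c$ times the sum, over non-frozen $k$, of $\mu[\operatorname{Cov}_k(f_t,\log f_t)]$. By Jensen's inequality the $k$-th term is at least $\cE_k(f_t)$. So $\frac d{dt}H(\nu_t|\mu)\le-cD(\nu_t)$.

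Two configurations which differ by one flip are close at every link. The contacts of a link of level $n$ change at total rate at most $Cw_n$. By \eqref{Conservation}, \eqref{NoSlip} and Lemma~\ref{Bad}, we get $|\frac d{dt}\nu_t(Q)|\le C(1+D(\nu_t))$. In view of \eqref{EntId}, there is $a_0>0$, independent of $N$, such that for $a\le a_0$
\[
\frac d{dt}H(\nu_t|\mu^a)\le C-cD(\nu_t).
\]
Since $H(\nu_0|\mu^a)=0$, convexity shows that $\rho_N=N^{-1/2}\int_0^{\sqrt N}\nu_t\,dt$ satisfies the assumptions of Proposition~\ref{Criterion}.

Let $\nu^a$ be a limit point of $(\rho_N)$, and let $\mathcal L$ be the generator on $\Z^3$. For a local function $F$ and $N$ large, $|\rho_N(\mathcal LF)|\le2\|F\|_\infty/\sqrt N$. So $\nu^a$ is stationary. As $Y_n\to2\pi a/q$ almost surely under $\nu^a$, the measures $\nu^a$, $0\le a\le a_0$, are mutually singular.
\end{proof}

\noindent\textbf{Technical lemmas.}
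Below, $\|\cdot\|$ is the norm of $L^2(\mu)$, and the index $n$ is dropped from $w_n,b_n,L_n,R_n$ when the level is clear. We use the following path bound. Let $u_0=0,u_1,\dots,u_I$ be fixed configurations, where $u_i$ differs from $u_{i-1}$ only at $x_i$. Suppose that $\Ham(\xi+u_i)\le\Ham(\xi)+h$ for all $i$ and all $\xi$ in an event $G$. Then $\mu(\xi)\le e^h\mu(\xi+u_{i-1})$ on $G$, so
\begin{equation}\label{Path}
\big\|\one_G\,\big(\phi-\phi(\cdot+u_I)\big)\big\|\le e^{h/2}\sum_i\sqrt{D_{x_i}} .
\end{equation}
Plates will always be turned one after the other, and each plate site by site in lexicographic order. During such a sweep the first sum in \eqref{Hamiltonian} changes by at most $\beta(w+1)\le2\beta b/\gamma$, and the contact terms by at most $C_0\kappa b/M$.

A plate is \emph{broken} if more than $w/(2q)$ of its contacts differ from its value.

\begin{lemma}\label{Plate}
Let $\beta$ be large enough, depending only on $q$. Given all other variables, a plate is broken with probability at most $e^{-w}$. If $\Pi$ resamples this plate, then
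\[
\|\phi-\Pi\phi\|^2\le w^2e^{2\beta(w+1)}\sum_{x\text{ in the plate}}D_x .
\]
\end{lemma}

\begin{proof}
The conditional law $\varpi$ of the plate is a Potts measure with free boundary and single-site fields on the contacts. The total oscillation of these fields is at most $C_0\kappa\gamma w/M\le w$. So for the first claim it suffices to prove the bound $e^{-2w}$ without fields, for $w\ge2$.

The random-cluster measure dominates independent percolation in which edges are closed with probability $p_0=qe^{-\beta}$ \cite[Theorem 3.21]{Grimmett}. Suppose that every self-avoiding dual path joining two opposite sides of the square has at least a fraction $1-1/(2q)$ of its edges crossing open edges. This fails with probability at most $2w\sum_{\ell\ge w}6^\ell p_0^{\ell/(2q)}$, which is at most $e^{-2w}$ for $\beta$ large. Then there is an open left-right crossing. By Menger's theorem there are also at least $(1-1/(2q))w$ edge-disjoint open crossings from bottom to top. They leave the bottom row for the last time at distinct contacts, and they all meet the left-right crossing. These contacts lie in one cluster, so the plate is not broken.

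The second claim is the canonical path bound (see \cite{Martinelli}). Given two configurations $\xi,\xi'$ of the plate, exchange their first $i$ sites to obtain $\zeta_i,\zeta'_i$. Then $\varpi(\xi)\varpi(\xi')\le e^{2\beta(w+1)}\varpi(\zeta_i)\varpi(\zeta'_i)$. Write $\phi(\xi')-\phi(\xi)$ as the sum of the $w^2$ increments $\phi(\zeta_{i+1})-\phi(\zeta_i)$, apply the Cauchy--Schwarz inequality, and sum over $(\zeta_i,\zeta'_i)$.
\end{proof}

Call a rotor $e$ \emph{unstable} if it is tight, its neighbours are tight, and one of the following holds:
\begin{itemize}
\item[(i)] $|X_e|\le1/2$;
\item[(ii)] $e$ is not the last rotor of its shaft, and it lies in a link $v$ with $|\tau_v|\ge\pi-\delta$ and $|X_f|>1/2$ for all $f\in v$.
\end{itemize}
The next lemma says that loose and unstable rotors are very unlikely at equilibrium, and that only a low energy barrier separates them from much more likely states.

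\begin{lemma}\label{Escape}
For every law $\nu$ and every rotor $e$ of level $n$,
\[
\nu(e\text{ is loose or unstable})\le Cw_n^2R_n\sum_{x\in e}D_x+Ce^{-b_n}.
\]
\end{lemma}

\begin{proof}
\emph{Loose rotors.} For a set $I$ of plates of $e$, let $G_I$ be the event that all of them are broken. If $\Pi$ resamples the plate $i\in I$, then Lemma~\ref{Plate} gives
\[
\|\one_{G_I}\phi\|\le\|\phi-\Pi\phi\|+\|\one_{G_I}\Pi\phi\|\le\|\phi-\Pi\phi\|+e^{-w/2}\|\one_{G_{I\setminus\{i\}}}\phi\| .
\]
A loose rotor has at least $M/(2q)\ge\gamma$ broken plates. Iterate this inequality and sum over the boundedly many sets $I$. Since $e^{2\beta(w+1)}\le CR$, this gives the bound for loose rotors.

\emph{Unstable rotors.} Put $U=-\kappa|X_e|^2+\sum_{v\ni e}V_v(X)$. For a tight rotor $f$, the average of $|X_f(j)-X_f|$ over $j$ is at most $2/q$. So the sum of the contact terms involving $e$ differs from $bU$ by at most $C_0\kappa b/q+C$. The constant $C$ accounts for the change of $w$ at a gear. Turning whole plates preserves tightness. We now turn plates of $e$ so as to lower $U$.

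In case (i), let $X^0$ be the initial value of $X_e$, and let $\omega$ be a $q$-th root of unity closest to it in argument. Turn the plates one by one to the value corresponding to $\omega$. Let $y\ge0$ be the increase of $\operatorname{Re}(\bar\omega X_e)$ achieved at some stage. Since $|\omega-\omega'|^2=2(1-\operatorname{Re}\bar\omega\omega')$ for $|\omega'|=1$, we have $|X_e-X^0|\le\sqrt{2y}$. Also $|X_e|^2\ge|X^0|^2-\pi^2/q^2+y^2$. So the change of $U$ is at most
\[
-\kappa y^2+C_0\sqrt y+\kappa\pi^2/q^2\le C_0(\kappa^{-1/3}+\kappa/q).
\]
At the end $y\ge1/2$, and the left-hand side is at most $-2$.

In case (ii), $e$ lies in at most one other link $v'$, and both its coefficients are $\pm1$. Turn $e$ by one unit $q/4$ times, in a direction for which $\tau_{v'}$ initially moves towards $0$. Either direction will do if $\tau_{v'}=0$ or $v'$ does not exist. After a total angle $t\le\pi/2$, the term $V_{v'}$ has increased by at most $t^2$, and $|\tau_v|\le\pi-t+\delta$. So the change of $U$ is at most
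\[
-2\pi t+2t^2+4\pi\delta .
\]
This never exceeds $4\pi\delta$, and it is at most $-2$ for $t=\pi/2$. While a unit turn is incomplete there is a further error of at most $C_0\kappa/q$.

In both cases, by \eqref{Choice}, $\Ham$ never rises by more than $\eps b+C$ along the path, and at the end it has dropped by at least $b-C$. Split the event that $e$ is unstable into boundedly many events $G$, according to the sequence of turns used. On each of them, \eqref{Path} gives
\[
\|\one_G\phi\|\le C\sqrt R\sum_{x\in e}\sqrt{D_x}+\|\one_G\,\phi(\cdot+u_I)\|\le C\sqrt R\sum_{x\in e}\sqrt{D_x}+Ce^{-b/2}.
\]
Squaring completes the proof.
\end{proof}

Apply Lemma~\ref{Escape} to the conditional Gibbs law of $e$ given the other variables. Then $D_x=0$ for $x\in e$, so
\begin{equation}\label{Conditional}
\mu(e\text{ is loose or unstable}\mid\text{the other variables})\le Ce^{-b_n}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{Bad}]
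Modifying one rotor changes $aQ$ by at most $4\pi$, so \eqref{Conditional} also holds for $\mu^a$. If $v$ is bad, then a rotor of $v$, or a neighbour of such a rotor, is loose or unstable. Here we use that every link contains a rotor which is not the last of its shaft. This proves the first claim.

A frozen rotor $e$ which is loose or unstable is loose or has $|X_e|\le1/2$. The latter event depends on $e$ alone, so it has the same probability under $\nu$ as under $\mu^a$. That probability is at most $Ce^{-b_N}$ by the first claim. For the other rotors use Lemma~\ref{Escape}. The second claim follows from \eqref{Scales} and from $\sup_n2^{-n}w_n^3R_n<\infty$.
\end{proof}

The next proof is a quantitative form of the two-block estimate from the theory of hydrodynamic limits \cite{GPV}.

\begin{proof}[Proof of Lemma~\ref{Transport}]
Let $s$ be a shaft of level $n$, with two distinct children $s',s''$. Let $v,v',v''$ be ordinary links in these three shafts. Let $T$ turn by $-1$ the rotors of $s$ after $v$, those of $s'$ before $v'$, and those of $s''$ before $v''$. The gear is unaffected, since $2-1-1=0$. So only the energies of $v,v',v''$ change, and
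\begin{equation}\label{Ratio}
z_v(\xi)\,\mu(\xi)=(z_{v'}z_{v''})(T\xi)\,\mu(T\xi).
\end{equation}
Perform $T$ rotor by rotor along the three shafts. At any stage, only boundedly many links and the terms of one rotor differ from their initial values, and each $X_e(j)$ has moved by at most $2\pi/q$. So $\Ham$ has changed by at most $\eps b+C$, \emph{whatever $\xi$ is}. Similarly $c/R\le z_v,z_{v'},z_{v''}\le CR$. Let $\Sigma$ be the sum of $\sqrt{D_x}$ over the non-frozen variables of the three shafts. No frozen rotor is turned, so \eqref{Path} gives
\[
\|\phi-\phi\circ T\|\le C\sqrt R\,\Sigma,\qquad\text{and also}\qquad\|\phi\circ T\|\le C\sqrt R .
\]

Let $F=Z_s-Z_{s'}Z_{s''}$. Then $|F|\le CR^2$. As $T$ modifies only one term in each of the three averages, $|F-F\circ T|\le CR^2/L$. By \eqref{Ratio},
\[
\nu\big((z_v-z_{v'}z_{v''})F\big)=\mu\big[z_v\big(\phi^2F-(\phi^2F)\circ T\big)\big]\le CR^4(\Sigma+1/L).
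\]
Averaging over $v,v',v''$ gives $\nu(F^2)\le CR^4(\Sigma+1/L)$.

Now split the children of each shaft of level $n$ into pairs, and average over the resulting $m^{n+1}/2$ triples $(s,s',s'')$. Levels $n$ and $n+1$ contain at most $Cm^np^nw^3$ variables. By the Cauchy--Schwarz inequality, the average of $\Sigma$ is at most
\[
Cm^{-n}\big(m^np^nw^3D(\nu)\big)^{1/2}=C2^{-4n}w^{3/2}D(\nu)^{1/2}.
\]
This is the step which needs the shafts to be much more numerous than they are long, and hence three dimensions. Finally, $Y_{n+1}-Y_n$ is $2^n$ times the average of $\log Z_s-\log(Z_{s'}Z_{s''})$, and this difference is at most $CR^2|F|$ in absolute value. Therefore
\[
\nu|Y_n-Y_{n+1}|\le C\,2^nR^4\,w\,2^{-2n}(1+D(\nu))\le C2^{-n/2}(1+D(\nu)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Top}]
Let $v$ be an ordinary link of a shaft $s$ of level $N$, and let $T_v$ turn by $-1$ all rotors of $s$ after $v$. This affects no link other than $v$. So $\mu^a(T_v\xi)=z'_v(\xi)\mu^a(\xi)$, where
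\[
z'_v=z_v\exp\big(a2^{-N}(\langle\tau_v+2\pi/q\rangle-\tau_v)\big).
\]
Let $Z'$ be the average of $z'_v$ over $s$, and let $F=Z'-1$. Then
\[
\mu^a\big((z'_v-1)F\big)=\mu^a(F\circ T_v^{-1}-F)\le CR/L .
\]
Averaging over $v$ gives $\mu^a(F^2)\le CR/L$, whence $\mu^a|\log Z'|\le CR^{3/2}2^{-4N}$.

Put $\alpha=2^{-N}2\pi a/q$. On good links $z'_v=e^\alpha z_v$, so Lemma~\ref{Bad} gives $\mu^a|\log Z'-\alpha-\log Z_s|\le CR^2e^{-b}$. Combine the two bounds, average over $s$, and multiply by $2^N$.
\end{proof}

The last proof exchanges two independent samples inside a random region, as in \cite{vdB,Sheffield}.

\begin{proof}[Proof of Lemma~\ref{Unique}]
Existence follows from compactness. Let $\xi,\xi'$ be independent samples of two Gibbs measures, and let $n$ be large. In each shaft of level $n$ choose $2^{7n-2}$ disjoint \emph{windows}, each made of $2\ell+2$ consecutive rotors, where $\ell=2^n$.

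For the middle link $v=\{e,f\}$ of a window put
\[
W=e^{-\Ham_v(\xi_e,\xi_f)-\Ham_v(\xi'_e,\xi'_f)},\qquad W^*=e^{-\Ham_v(\xi'_e,\xi_f)-\Ham_v(\xi_e,\xi'_f)}.
\]
Given $\xi,\xi'$, declare these links \emph{cut}, independently, with probability $\min(1,W^*/W)$. In the joint weight a cut link contributes $\min(W,W^*)$, which is invariant under exchanging $\xi$ and $\xi'$ on one side of it. All other factors are invariant under exchanging $\xi$ and $\xi'$ in all their arguments.

Suppose that every shaft of level $n$ has a cut link, and condition on the position of the first one in each shaft. The joint law is then invariant under exchanging $\xi$ and $\xi'$ in the finite region before these links. So it suffices to show that the probability of this event tends to $1$ as $n\to\infty$.

By \eqref{Conditional} and \eqref{Scales}, with probability tending to $1$ all rotors of level $n$ are tight in both samples. Condition on all rotors which are not interior to a window, and on the configuration of each interior rotor up to turning. This determines which rotors are tight, and we assume that all those of level $n$ are. For each interior rotor choose a representative with $|\theta_e|\le\pi/q$, and let $t_e\in\Z_q$ be the turn relative to it.

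The windows are now independent. In each of them, $(t_e)$ is a walk on $\Z_q$ with independent increments, conditioned on its endpoints. The law $\chi$ of an increment is proportional to $e^{-\Ham_v}$, so $\chi(t+1)\ge c\chi(t)/R$. Since $\max\chi\ge1/q$, all non-trivial Fourier coefficients of $\chi$ have modulus at most $1-c/R$. As $\ell/R\to\infty$, a sum of $\ell$ or more increments takes each value with probability between $1/(2q)$ and $2/q$.

Two tight rotors with $|\theta_e|,|\theta_f|\le\pi/q$ have link energy at most $\eps b$. Since $\Ham_v\ge0$, the middle increment satisfies $\chi(0)\ge e^{-\eps b}/q$. So in each sample the two middle rotors have $t_e=t_f=0$ with probability at least $\chi(0)/(8q)\ge c/R$. If this happens in both samples, then $W^*/W\ge e^{-2\eps b}$. Each window is thus cut with probability at least $cR^{-4}$. The conditional probability that some shaft has no cut is at most $m^n\exp(-c2^{6n})$, which tends to $0$.
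\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{Proof2}

Under $P$, the even spins are drawn from their Ising conditional law given the odd ones, and conversely. So $P^2$ acts on the even spins as an autonomous kernel $\cK$. If $\nu\cK=\nu$, and if $\nu'$ is the law of the odd spins after one step from $\nu$, then $\nu\otimes\nu'$ is stationary for $P$. It is therefore enough to construct stationary measures for $\cK$.

In this section $\mu$ and $\mu^a$ denote the marginals on the even spins of the truncated system, and $\Pi_B,\cE_B$ refer to this $\mu$. All terminals are even, so \eqref{Compare} holds with the same proof. Let $\cK_N$ resample first the odd spins and then the non-frozen even spins. It preserves $\mu$.

Parallel updating causes two difficulties: many spins change in one step, and the loss of entropy does not directly control $D(\nu)$. The pendants deal with the first. If $J_0$ is large, a pendant copies its terminal, and the terminal then copies its pendant, with probability close to $1$ whatever the other spins are. So the set of variables changed by $\cK_N$ is dominated by independent percolation with a density $r$ as small as we wish. We fix $J_0$ so that
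\begin{equation}\label{Lazy}
2^Mr^{M/(2q)}\le e^{-\gamma}.
\end{equation}

For the second we separate an independent noise from the updating rule, an idea also used in \cite{MT}. Under $\mathbb E_u$, let the random set $S$ contain each non-frozen even site independently with probability $u$. For a small constant $u_*>0$ put
\[
\cS_N=\frac1{u_*}\int_0^{u_*}\mathbb E_u[\Pi_S]\,du .
\]
We take $u_*$ so small that $S$ meets the terminals of a given variable with probability at most $r$. We also require that $S$, with sites at distance $2$ regarded as adjacent, does not percolate. Since $\Pi_S$ acts independently on the clusters of $S$, there is then an infinite volume kernel $\cS$ such that $\cS_NF\to\cS F$ uniformly for every local function $F$ of $\xi$.

\begin{lemma}\label{Dissipation}
If $u_*$ is small enough, then every law $\nu$ satisfies
\[
H(\nu|\mu)-H(\nu\cK_N|\mu)\ge cD(\nu\cS_N).
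\]
\end{lemma}

\begin{proof}
Mark each edge of $\Z^3$ independently with probability $u_*^{1/6}$. Each value of an odd spin has probability bounded below. So for $u_*$ small we can realise the update of the odd spins as follows. A spin incident to a marked edge is drawn uniformly, and the other spins are drawn from a suitable residual rule.

Let $S$ be the set of non-frozen even sites whose six edges are all marked. It has the law described by $\mathbb E_{u_*}$. Given the marks, the output of $\cK_N$ does not depend on the input in $S$. Write $H_B$ for the relative entropy of the marginals of $\nu$ and $\mu$ on $B$, and put $h(u)=\mathbb E_uH_{S^c}$. Joint convexity and data processing give $H(\nu\cK_N|\mu)\le h(u_*)$, while $h(0)=H(\nu|\mu)$.

Let $f=d\nu/d\mu$. Differentiating in $u$ and using the chain rule for entropy, we get
\[
-h'(u)\ge\sum_k\mathbb E_u\big[H_{S^c}-H_{(S\cup\{k\})^c}\big]=\sum_k\mathbb E_u\,\cE_{S\cup\{k\}}(\Pi_Sf)\ge\sum_k\mathbb E_u\,\cE_k(\Pi_Sf),
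\]
where $k$ runs over the non-frozen even sites. Integrate over $u$, use the convexity of $\cE_k$, and apply \eqref{Compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
If $\varpi$ is a Gibbs measure for $\varphi$, then $\varpi(d\eta)P(d\sigma|\eta)$ is a Gibbs measure for the Hamiltonian $-\sum_{k,l}J_{kl}\sigma_k\eta_l$. This Hamiltonian describes two non-interacting copies of our Ising model, so it has a unique Gibbs measure by Theorem~\ref{T1}. Hence $\varpi$ is unique.

Let $\nu_t=\mu^a\cK_N^t$ and $\tilde\nu_t=\nu_t\cS_N$. Take $\sigma$ with law $\nu_t$, and draw from it $\sigma'$ by $\cK_N$ and $\tilde\sigma$ by $\cS_N$. By \eqref{Lazy}, each of these two steps changes more than a fraction $1/(2q)$ of the contacts of a given rotor of level $n$ with probability at most $e^{-b_n}$. So at a link of level $n$, both $\sigma$ and $\sigma'$ are close to $\tilde\sigma$, except with probability at most $Ce^{-b_n}$. Apply \eqref{Conservation} and \eqref{NoSlip}, with $\tilde\sigma$ in the role of $\xi$, and then Lemma~\ref{Bad}. This gives
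\[
|\nu_t(Q)-\tilde\nu_t(Q)|+|\nu_{t+1}(Q)-\tilde\nu_t(Q)|\le C(1+D(\tilde\nu_t)).
\]
Combine this with \eqref{EntId}, Lemma~\ref{Dissipation} and $H(\tilde\nu_t|\mu)\le H(\nu_t|\mu)$. For $a$ below a constant $a_0>0$ we obtain
\[
H(\nu_{t+1}|\mu^a)\le H(\nu_t|\mu^a)+C-cD(\tilde\nu_t),\qquad H(\tilde\nu_t|\mu^a)\le H(\nu_t|\mu^a)+C(1+D(\tilde\nu_t)).
\]
Let $\bar\nu_N$ be the average of $\nu_t$ over $0\le t<\lceil\sqrt N\rceil$. By summation and convexity, $\rho_N=\bar\nu_N\cS_N$ satisfies the assumptions of Proposition~\ref{Criterion}.

Let $\nu^a$ be a limit point of $(\bar\nu_N)$. It is stationary for $\cK$, being a limit of time averages. Proposition~\ref{Criterion} shows that $Y_n\to2\pi a/q$ almost surely under $\nu^a\cS$. So $\nu^a$ is carried by the set of $\sigma$ such that $\cS(\sigma,\{Y_n\to2\pi a/q\})=1$. These sets are disjoint for distinct $a\in[0,a_0]$. Hence the measures $\nu^a$ are mutually singular, and so are the stationary measures of $P$ built from them.
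\end{proof}

\end{document}
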